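\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Almost commuting varieties for simple Lie algebras]{Almost commuting varieties and commuting schemes for simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\renewcommand{\sp}{\mathfrak{sp}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\quo}{/\!/}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\codim}{\operatorname{codim}}
\newtheorem{Thm}{Theorem}[section]
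\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We attach an almost commuting scheme to every cover of a nonzero adjoint orbit in a simple Lie algebra. We prove that it is reduced of the expected dimension, and determine when it is irreducible and when it is normal. We also show that the higher Chevalley restriction conjecture of Chen and Ng\^o fails for every simple Lie algebra outside types $A$ and $C$.
\end{abstract}
\maketitle

\section{Introduction}\label{S_intro}
Let $\g$ be a complex simple Lie algebra of rank $r$ and $G$ the corresponding simply connected group. Fix a maximal torus $T$, with Lie algebra $\h$ and Weyl group $W$. The commuting scheme $C_d(\g)\subset\g^{\oplus d}$ is given by the equations $[x_i,x_j]=0$. Thus $C_2(\g)$ is the zero fiber of the commutator map $\mu:\g^{\oplus 2}\to\g$. It is irreducible of dimension $\dim\g+r$, \cite{R}, and Sempliner and Yang \cite{SY} recently proved that it is normal and Cohen--Macaulay.

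For $\sl_n$, Gan and Ginzburg \cite{GG} obtained a reduced complete intersection by allowing the commutator to have rank one. Losev found a symplectic counterpart.

\begin{Thm}[Theorems 1.2 and 1.3 in \cite{L}]\label{Thm:Losev}
Let $\g=\sp_{2n}=S^2\C^{2n}$. The subscheme $X_n\subset\g^{\oplus 2}\oplus\C^{2n}$ given by $[x,y]+i^2=0$ is a reduced irreducible complete intersection of dimension $2n^2+3n$. Moreover, $X_n\quo G\cong C_2(\g)\quo G\cong\h^{\oplus 2}/W$.
\end{Thm}

The proof in \cite{L} starts by placing $x,y$ in a common Borel subalgebra, and it is shown there that this step fails outside types $A$ and $C$. Our first goal is to extend the geometric part of Theorem \ref{Thm:Losev} to all $\g$ and all orbits.

Let $\Orb\subset\g$ be a nonzero adjoint orbit and $M\to\Orb$ a connected finite $G$-equivariant cover. Let $Y$ be the normalization of $\overline{\Orb}$ in the field $\C(M)$, and $\phi:Y\to\g$ the natural finite map. We define the almost commuting scheme by
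\begin{equation}\label{eq:X}
X(Y)=\{(x,y,v)\in\g^{\oplus 2}\times Y\mid [x,y]+\phi(v)=0\}.
\end{equation}
The double cover of the minimal nilpotent orbit of $\sp_{2n}$ gives $Y=\C^{2n}$ and $X(Y)=X_n$. We call $\Orb$ {\it small} if it is the minimal nilpotent orbit and $\g$ has type $A$ or $C$.

\begin{Thm}\label{Thm:main}
For all $\g,\Orb,M$ as above, the following hold.
\begin{enumerate}
\item $X(Y)$ is a reduced Gorenstein scheme of pure dimension $\dim\g+\dim\Orb$. It is a complete intersection in $\g^{\oplus 2}\times Y$.
\item $X(Y)$ is irreducible, except when $\g=\sl_n$, $n\geqslant 3$, and $\Orb$ is small. In that case it has $n-1$ components.
\item $X(Y)$ is normal if and only if $\Orb$ is not small.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{Cor:fibers}
The map $\mu$ is flat over $\g\setminus\{0\}$. For $z\neq0$, the fiber $\mu^{-1}(z)$ is a reduced complete intersection of dimension $\dim\g$. It is reducible exactly when $\g=\sl_n$, $n\geqslant 3$, and $Gz$ is small. It is non-normal exactly when $r\geqslant 2$ and $Gz$ is small.
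\end{Cor}

The small orbits were treated in \cite{N,GG,L,Go}. For $\sl_n$, other orbits can be approached through quivers, \cite{CB}, and the flatness statement for the group $\SL_n$ is proved in \cite{LL}. Our argument is uniform in $\g$. From \cite{L} we take the strategy of reducing to the locus where $x$ is regular semisimple.

Our second goal is to find out how far the last isomorphism in Theorem \ref{Thm:Losev} extends. Chen and Ng\^o \cite{CN1} conjectured that the restriction map
$$\res_d:\C[C_d(\g)]^G\to\C[\h^{\oplus d}]^W$$
is an isomorphism for all $\g$ and $d$. This is known for $d\leqslant 2$, \cite{LNY}, and for all $d$ in type $A$, \cite{V,D}, and in type $C$, \cite{CN2}. The conjecture turns out to be false in every other type.

\begin{Thm}\label{Thm:Chevalley}
The map $\res_d$ is an isomorphism for all $d$ if and only if $\g$ has type $A$ or $C$. More precisely:
\begin{enumerate}
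\item In type $G_2$ it is an isomorphism if and only if $d\leqslant 2$.
\item In type $B_n$, $n\geqslant 3$, it is an isomorphism if and only if $d\leqslant 3$.
\item In type $D_n$, $n\geqslant 4$, it is an isomorphism if and only if $d\leqslant 3$, or $d=4$ and $n\leqslant 6$.
\item It is not an isomorphism in types $F_4,E_8$ for $d\geqslant 4$, nor in types $E_6,E_7$ for $d\geqslant 5$.
\end{enumerate}
In all the negative cases listed, $C_d(\g)\quo G$ is not reduced.
\end{Thm}

For example, $\det(\tr x_ix_j)_{i,j=1}^4$ is a nonzero nilpotent function on $C_4(\so_7)$. Six pairs $(\g,d)$ are left undecided: $d=3$ in types $F_4,E_6,E_7,E_8$, and $d=4$ in types $E_6,E_7$.

Parts (2) and (3) contradict the published theorem of Song, Xia and Xu \cite{SXX}, which asserts the conjecture for all orthogonal groups. Their proof rests on a degree bound which, in the notation of Section \ref{SS_criterion}, says that $e_k=0$ for $k>n$. We prove this bound in the positive cases above and disprove it in the others.

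The counterexamples were suggested by the conjecture of Cachazo, Douglas, Seiberg and Witten on pairs of odd supercommuting elements of $\g$, see \cite{W,EK}. It predicts that the quadratic invariant $S$ satisfies $S^{h^\vee-1}\neq0$, where $h^\vee$ is the dual Coxeter number. Under Schur--Weyl duality, $S^k$ corresponds to the Gram determinant of $k$ commuting elements, which vanishes on $\h^{\oplus k}$ for $k>r$. So the failure for $G_2$ and $\so_7$ is implicit in that work, although we have not seen this pointed out. Chang \cite{Ch} observed that a super analog of $\res_d$ is not an isomorphism for $\so_7$. Our proofs do not use these results.

\section{Properties of almost commuting varieties}
We identify $\g$ with $\g^*$ by the Killing form $(\cdot,\cdot)$. The variety $M$ is symplectic with moment map $\phi$. In particular, for $a\in\g$ and $v\in M$,
\begin{equation}\label{eq:moment}
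d_v(\phi,a)=0\iff a\in\g_v,
\end{equation}
where $\g_v$ is the Lie algebra of the stabilizer. The torus $T$ acts on $M$ with finite kernel and isotropic orbits, so $\dim M\geqslant 2r$. For a subspace $\af\subset\g$, we write $M_\af\subset M$ and $Y_\af\subset Y$ for the subschemes given by $(\phi,a)=0$, $a\in\af$. We define $X(M)$ as in (\ref{eq:X}).

The variety $Y$ consists of finitely many $G$-orbits. Each is a point or a cover of a nonzero adjoint orbit, and those other than $M$ have codimension at least $2$. Also, $Y$ is Gorenstein. For nilpotent $\Orb$ this holds because $Y$ has symplectic singularities, \cite[Lemma 2.5]{L2}, and these are Gorenstein, \cite{B}. In general, Jordan decomposition gives $Y=G\times^LY_L$, where $L$ is a Levi subgroup and $Y_L$ is the variety attached to a cover of a nilpotent $L$-orbit.

\subsection{Torus actions}
Let $S\subset T$ be a subtorus with Lie algebra $\s$.

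\begin{Lem}\label{Lem:torus}
\begin{enumerate}
\item If nonempty, $M_\s$ is a reduced local complete intersection of pure codimension $\dim S$ in $M$. Its singular points are those with infinite stabilizer in $S$.
\item If $\Orb$ is not small, the singular locus of $M_\s$ has codimension at least $2$ in $M_\s$.
\end{enumerate}
\end{Lem}
\begin{proof}
Only finitely many subtori $S'\subset S$ occur as connected stabilizers. Fix one, of dimension $k$, and a component $F$ of $M^{S'}$. Then $F$ is a smooth symplectic subvariety. The torus $S'$ acts on a normal space to $F$ with finite kernel, and its weights come in opposite pairs. Hence $\codim F\geqslant 2k$. On the open part of $F$ where the connected stabilizer is $S'$, the moment map for $S$ has constant rank $\dim S-k$. So $M_\s$ meets this part in dimension at most
$$(\dim M-\dim S)-(\codim F-k)\leqslant(\dim M-\dim S)-k.$$
Together with (\ref{eq:moment}), this proves (1).

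Suppose the singular locus has codimension $1$. Then there are $S',F$ as above with $k=1$, $\codim F=2$, and a point $v\in F\cap M_\s$. Write $\g=\uf^-\oplus\lf\oplus\uf$ according to the signs of the weights of $S'$. Then $w=\phi(v)$ lies in $\lf$, and the normal plane to $F$ at $v$ is $[\uf^-,w]\oplus[\uf,w]$. Thus $\ad w$ has rank one on $\uf$.

The connected center of the Levi subgroup $L$ fixes $v$ and acts trivially on $T_vF=[\lf,w]$. So it acts on the normal plane symplectically with finite kernel, and therefore equals $S'$. It follows that $\lf'=[\lf,\lf]$ has rank $r-1$. Since $w\perp\s$, we have $w\in\lf'$.

Let $V\subset\uf$ be the irreducible $\lf'$-module generated by the simple root vector outside $\lf$. It is faithful because the Dynkin diagram of $\g$ is connected. So $w$ acts on $V$ as a traceless operator of rank one. An irreducible semisimple subalgebra of $\mathfrak{gl}(V)$ containing such an operator is $\sl(V)$ or $\sp(V)$, see \cite[Chapter 1]{K}. In both cases $w$ is nilpotent and $\dim Lw=2(r-1)$. Hence $\dim\Orb=2r$. The minimal nilpotent orbit has dimension $2h^\vee-2$, which exceeds $2r$ outside types $A$ and $C$. So $\Orb$ is small.
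\end{proof}

\subsection{Dimension bound}
Let $\pi:X(M)\to\g$ be the projection to $x$, and $X(M)^{reg}$ the preimage of the regular semisimple locus. For regular $x\in\h$, the equation in (\ref{eq:X}) says that $\phi(v)\perp\h$ and determines the $\h^\perp$-component of $y$. So we have a scheme isomorphism
\begin{equation}\label{eq:reg}
X(M)^{reg}\cong G\times^{N_G(T)}(\h^{reg}\times\h\times M_\h).
\end{equation}
The same holds with $Y$ in place of $M$.

\begin{Lem}\label{Lem:density}
If nonempty, $X(M)$ is a reduced local complete intersection of pure dimension $\dim\g+\dim M$, and $X(M)^{reg}$ is dense in it. Its components correspond to the $W$-orbits on the set of components of $M_\h$.
\end{Lem}
\begin{proof}
The algebra $\g$ is a finite union of decomposition classes $J=G(\z^{reg}+e)$. Here $\lf\supset\h$ is a Levi subalgebra with center $\z$, the set $\z^{reg}$ consists of the elements of $\z$ with centralizer $\lf$, and $e\in\lf$ is nilpotent. Every $x\in\z^{reg}+e$ has the same centralizer $\lf_e$, and $\dim J=\dim\g-\dim\lf_e+\dim\z$. Since $[x,\g]=\lf_e^\perp$, the fiber $\pi^{-1}(x)$ is an affine bundle of rank $\dim\lf_e$ over $M_{\lf_e}$. Therefore
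\begin{equation}\label{eq:stratum}
\dim\pi^{-1}(J)=\dim\g+\dim\z+\dim M_{\lf_e}.
\end{equation}

Assume $\lf\neq\h$. We claim that $M_{\lf_e}\subset M_\z$ contains no component $Z$ of $M_\z$. Indeed, $Z$ is $L$-stable, so $\{a\in\lf\mid a\perp\phi(Z)\}$ is an ideal of $\lf$. The subalgebra $\lf_e$ contains $\z$ and meets every simple ideal of $\lf$ nontrivially. So $Z\subset M_{\lf_e}$ would imply $Z\subset M_\lf\subset M_\h$. This is impossible, since $\dim M_\h<\dim Z$ by Lemma \ref{Lem:torus}.

Thus $\dim\pi^{-1}(J)<\dim\g+\dim M$ whenever $\lf\neq\h$. On the other hand, $X(M)$ is cut out by $\dim\g$ equations in the smooth variety $\g^{\oplus 2}\times M$. So every component has dimension at least $\dim\g+\dim M$ and meets $X(M)^{reg}$. The remaining claims follow from (\ref{eq:reg}) and Lemma \ref{Lem:torus}, as a generically reduced local complete intersection is reduced.
\end{proof}

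\begin{Rem}
This proof works for any connected reductive group and any connected smooth Hamiltonian variety on which a maximal torus acts with finite kernel. For $\GL_n$ acting on $T^*\C^n$, it recovers the reducedness and the $n+1$ components found in \cite{GG}.
\end{Rem}

\subsection{Connectedness}
We will use Grothendieck's connectedness theorem, \cite[XIII.2.1]{SGA}, in the following form. Let $\mathcal Y$ be a normal affine variety with a $\C^\times$-action contracting it to a point. Let $Z\subset\mathcal Y$ be cut out by $k$ homogeneous functions of positive degree. Then $Z$ is not a union of two proper closed subsets meeting in dimension less than $\dim\mathcal Y-k-1$.

\begin{Lem}\label{Lem:irreducible}
Suppose that $r\geqslant 2$ and $\Orb$ is not small. Then $M_\s$ is nonempty and irreducible for every subtorus $S\subset T$.
\end{Lem}
\begin{proof}
Put $k=\dim S$ and $m=\dim Y-k$, so that $m\geqslant r\geqslant 2$. Take the closure of $\{(tw,t)\mid w\in\Orb,\ t\neq0\}$ in $\g\times\C$, and let $\mathcal Y$ be its normalization in the function field of $Y\times\C^\times$. The group $G\times\C^\times$ acts on $\mathcal Y$. Since $\mathcal Y$ is irreducible and finite over $\g\times\C$, the $\C^\times$-action contracts it to a point.

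The locus $t\neq0$ in $\mathcal Y$ is $Y\times\C^\times$. The locus $\mathcal Y_0$ where $t=0$ has pure dimension $\dim Y$ and is finite over the nilpotent cone. So $\mathcal Y_0$ is a finite union of points and covers of nonzero nilpotent orbits, and its non-open orbits have dimension at most $\dim Y-2$. Being normal, $\mathcal Y$ is smooth along the open orbits of $\mathcal Y_0$.

Let $Z\subset\mathcal Y$ be the preimage of $\s^\perp\times\C$. It contains the vertex, and all its components have dimension at least $m+1$. By (\ref{eq:moment}), $Z$ is smooth at every point that has finite stabilizer in $S$ and lies in $M\times\C^\times$ or in an open orbit of $\mathcal Y_0$. The remaining points of $Z$ form a set of dimension at most $m-1$. This follows from Lemma \ref{Lem:torus}(2) for $M$, from Lemma \ref{Lem:torus}(1) for the other orbits of positive dimension in $Y$ and $\mathcal Y_0$, and from $m\geqslant 2$ for the fixed points.

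So distinct components of $Z$ could meet only in dimension at most $m-1$. By the connectedness theorem, $Z$ is irreducible. The complement of the open subset $M_\s\times\C^\times$ in $Z$ has dimension at most $m$. Hence this open subset is nonempty and irreducible.
\end{proof}

\subsection{Singular locus}
Here we exploit the action of $\SL_2$ on pairs $(x,y)$ by linear substitutions, which preserves $[x,y]$.

\begin{Lem}\label{Lem:R1}
Suppose that $r\geqslant 2$ and $\Orb$ is not small. Then $X(M)$ is smooth in codimension $1$.
\end{Lem}
\begin{proof}
Assume that the singular locus has a component $D$ of codimension $1$. It is stable under $G\times\SL_2$. By (\ref{eq:reg}) and Lemma \ref{Lem:torus}(2), it misses $X(M)^{reg}$.

{\it Step 1}. Let $J=G(\z^{reg}+e)$ be the class containing the generic point of $\pi(D)$, so $\lf\neq\h$. The fibers of $\pi$ over $J$ all have the same dimension, and $\dim\pi^{-1}(J)\leqslant\dim D$ by Lemma \ref{Lem:density}. Hence $\pi(D)$ is dense in $\overline J$.

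Take a general point $(x,y,v)\in D$, conjugated so that $x\in\z^{reg}+e$. By $\SL_2$-stability, the line $x+\C y$ lies in $\overline J$. So $y$ lies in the tangent space $T_x\overline J$, which is $[x,\g]+\z$ by generic smoothness. Therefore $\phi(v)\in[x,[x,\g]]$. Equivalently, $v\in M_\af$, where
$$\af=\ker(\ad x)^2=\{a\in\lf\mid[e,[e,a]]=0\}.$$
As in (\ref{eq:stratum}), we get $\dim D\leqslant\dim\g+\dim\z+\dim M_\af$. In other words, $\dim M_\af\geqslant\dim M-\dim\z-1$.

{\it Step 2}. Choose a nonzero $\sl_2$-triple $(e',h',f')$ in $\lf$, with $e'=e$ if $e\neq0$. After conjugating by $L$, we may assume $h'\in\h$. Then $\s=\z\oplus\C h'$ is the Lie algebra of a subtorus $S\subset T$, and $\af\supset\s\oplus\C e'$.

By Lemmas \ref{Lem:torus} and \ref{Lem:irreducible}, $M_\s$ is irreducible of dimension $\dim M-\dim\z-1$. So Step 1 shows that $(\phi,e')$ vanishes on $M_\s$. The Weyl element of the triple normalizes $\s$, so $(\phi,f')$ vanishes on $M_\s$ too. In particular, $M_\s$ is stable under $U=\exp(\C e')$.

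{\it Step 3}. Let $v\in M_\s$ be a general point. Its stabilizer in $S$ is finite. Since the singular locus of $M_\s$ has codimension at least $2$, the orbit $Uv$ misses this locus.

As $(\phi,e')$ vanishes on $M_\s$, its differential at $v$ is a combination of the differentials of the defining equations. By (\ref{eq:moment}), $e'+a\in\g_v$ for some $a\in\s$. If $[a,e']\neq0$, then $e'+a$ is $U$-conjugate to $a$. This gives a point of $Uv$ with infinite stabilizer in $S$, which we have excluded. So $[a,e']=0$, and $e'\in\g_v$ by Jordan decomposition. In the same way $f'\in\g_v$. Hence $h'\in\g_v$, contradicting the finiteness of the stabilizer in $S$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
Apply Lemma \ref{Lem:density} to each orbit of positive dimension in $Y$. Over a fixed point of $Y$ lies the commuting variety, of dimension $\dim\g+r\leqslant\dim\g+\dim Y-r$. We conclude that
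\begin{equation}\label{eq:boundary}
\dim\bigl(X(Y)\setminus X(M)\bigr)\leqslant\dim\g+\dim Y-\min(2,r).
\end{equation}
The scheme $X(Y)$ is nonempty, as every element of $\g$ is a commutator. It is cut out by $\dim\g$ equations in the Gorenstein variety $\g^{\oplus 2}\times Y$. So it is a Gorenstein complete intersection there, with $X(M)$ as a dense reduced open subscheme. This proves (1).

Suppose $\Orb$ is not small. If $r\geqslant 2$, then $X(Y)$ is irreducible by Lemmas \ref{Lem:density} and \ref{Lem:irreducible}. It is normal by Lemma \ref{Lem:R1}, the bound (\ref{eq:boundary}) and Serre's criterion. If $\g=\sl_2$, the bracket identifies $\Lambda^2\g$ with $\g$, so each nonzero fiber of $\mu$ is an $\SL_2$-torsor. Since $Y=\Orb$ in this case, $X(Y)$ is smooth and irreducible.

Suppose $\Orb$ is small. For $\g=\sp_{2n}$, $n\geqslant 1$, the variety $Y$ is $\C^{2n}$ or $\C^{2n}/\{\pm1\}$. In Darboux coordinates $Y_\h$ is given by $p_iq_i=0$, $i=1,\ldots,n$. It has $2^n$ components, permuted transitively by $W$.

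For $\g=\sl_n$, $n\geqslant 3$, the orbit $\Orb$ is simply connected, and $M_\h$ consists of the matrices $(p_iq_j)\neq0$ with all $p_iq_i=0$. Its components are indexed by the nonempty proper subsets of $\{1,\ldots,n\}$, on which $p$ is to be supported. They form $n-1$ orbits under $W$.

Lemma \ref{Lem:density} now gives (2). In both small cases $Y_\h$ is connected and reducible, so $X(Y)$ is not normal by (\ref{eq:reg}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:fibers}]
Take $M=G/G_z^\circ$, viewed as a cover of $G(-z)$. Then $X(M)=G\times^{G_z^\circ}\mu^{-1}(z)$. Since $G_z^\circ$ is connected, $\mu^{-1}(z)$ has the same number of components as $X(M)$. It is reduced, or normal, exactly when $X(M)$ is.

If $Gz$ is small and $r\geqslant 2$, the descriptions above show that two components of $M_\h$ meet in $M$, so $X(M)$ is not normal. For $r=1$ the fibers are smooth. Finally, a morphism of smooth varieties whose fibers have the expected dimension is flat.
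\end{proof}

\section{Invariants of commuting schemes}
Let $I\subset\C[\g^{\oplus d}]$ be the ideal of $C_d(\g)$. Since $G$ is reductive, every element of $I^G$ has the form
\begin{equation}\label{eq:ideal}
\sum_{i<j}([x_i,x_j],F_{ij}(x))
\end{equation}
for equivariant polynomial maps $F_{ij}:\g^{\oplus d}\to\g$.

A commuting tuple lies in a Borel subalgebra, so its orbit closure meets $\h^{\oplus d}$. Hence $\ker(\res_d)$ is the nilradical. Also, $C_d(\g)$ is an equivariant retract of $C_{d+1}(\g)$. So if $\res_d$ is not injective, neither is $\res_{d+1}$.

\subsection{Type $G_2$}
We deform the commuting equations to those of $\so_3$, a device known in gauge theory as the mass deformation.

\begin{Lem}\label{Lem:G2}
In type $G_2$, the map $\res_3$ is not injective.
\end{Lem}
\begin{proof}
Let $\Sigma\subset\g^{\oplus 3}$ be the set of solutions of
$$[x_1,x_2]=x_3,\qquad[x_2,x_3]=x_1,\qquad[x_3,x_1]=x_2.$$
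These are the homomorphisms $\so_3\to\g$, so $(x_i,x_j)=\kappa\,\delta_{ij}$ on $\Sigma$ for a function $\kappa$. A long root and a short root orthogonal to it give two commuting copies of $\sl_2$ in $\g$. The zero map, these two copies and their diagonal give the values $\kappa=0,c,3c,4c$, for some $c\neq0$.

Let $\mathcal F_m$ be the space of restrictions to $\Sigma$ of invariants of degree at most $m$. By (\ref{eq:ideal}), a homogeneous element of $I^G$ of degree $m$ restricts to an element of $\mathcal F_{m-1}$.

Assume that $\res_3$ is injective. The group $W\subset\operatorname{O}(\h)$ is dihedral of order $12$. So its invariants on $\h^{\oplus 3}$ of degree at most $5$ are $\operatorname{O}(\h)$-invariant, and are polynomials in the functions $(x_i,x_j)$. Hence every homogeneous $G$-invariant of degree at most $5$ is congruent to such a polynomial modulo $I^G$. By induction on the degree, $\mathcal F_5$ is spanned by $1,\kappa,\kappa^2$.

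The Gram determinant $\det((x_i,x_j))$ vanishes on $\h^{\oplus 3}$, since $\dim\h=2$. So it lies in $I^G$, and therefore $\kappa^3\in\mathcal F_5$. Thus $\kappa$ satisfies a monic cubic equation. But it takes four distinct values, a contradiction.
\end{proof}

\subsection{A criterion for orthogonal algebras}\label{SS_criterion}
Let $\g=\so_N$, $n=\lfloor N/2\rfloor$, and $R=\C[C_d(\g)]^{\operatorname{O}_N}$. In $\C[t_1,\ldots,t_d]$, let $A^-$ be the space of odd polynomials and $A^+$ the space of even polynomials without constant term. Evaluating a polynomial $f$ on the universal commuting tuple gives a matrix over $\C[C_d(\g)]$, also denoted by $f$. It is symmetric for $f\in A^+$ and skew-symmetric for $f\in A^-$.

By the first fundamental theorem, \cite{P}, the algebra $R$ is generated by the traces $\tr f$, $f\in A^+$. As in \cite{CN2,SXX}, define $e_k(f)\in R$ by
$$\det(1+sf)^{1/2}=\sum_{k\geqslant0}e_k(f)s^k\in R[[s]].$$
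Then $e_k$ is a homogeneous polynomial map of degree $k$ on $A^+$, and $e_1(f)=\frac12\tr f$. Each $e_k(f)$ is a polynomial, independent of $N$, in the traces of powers of $f$.

\begin{Lem}\label{Lem:criterion}
The following are equivalent:
\begin{enumerate}
\item $\res_d$ is an isomorphism;
\item $\res_d$ is injective;
\item $e_{n+1}(q)=0$ for every quadratic form $q\in A^+$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write a point of $\h^{\oplus d}$ as $(v_1,\ldots,v_n)$ with $v_i\in\C^d$. There $e_k(f)$ is the $k$th elementary symmetric function of $f(v_1),\ldots,f(v_n)$. So (2) implies (3). Clearly (1) implies (2).

Assume (3). Applying the identity $e_{n+1}(t_1^2+\cdots+t_d^2)=0$ to the commuting skew-symmetric matrices $a_1,\ldots,a_d$ gives $e_{n+1}(a_1^2+\cdots+a_d^2)=0$ for all $a_i\in A^-$. The same holds for odd power series $a_i$, in the graded completion of $R$.

Any $f\in A^+$ can be written as $\sum b_{ij}t_it_j$, with $b$ a symmetric matrix of even polynomials. If $b(0)$ is invertible, then $b=\gamma^{\top}\gamma$ for a matrix $\gamma$ of even power series. So $f$ is a sum of $d$ squares of odd series. By Zariski density, $e_{n+1}$ vanishes on all of $A^+$.

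Multiplicativity of the determinant, applied to $(1+\epsilon g)(1+sf)$, gives
\begin{equation}\label{eq:recursion}
e_1(g)e_k(f)=(de_{k+1})_f(g)+(de_k)_f(gf),\qquad f,g\in A^+.
\end{equation}
Hence the elements $e_k(f)$ span $R$, and $e_k=0$ for all $k>n$. So polarization yields a surjection $\bigoplus_{k\leqslant n}S^kA^+\to R$. Its composition with restriction is the standard isomorphism onto
$$\C[\h^{\oplus d}]^{W(B_n)}=S^n(\C\oplus A^+).$$
Thus $R\cong\C[\h^{\oplus d}]^{W(B_n)}$. This proves (1) for odd $N$.

For $N=2n$ we have $\C[C_d(\g)]^G=R\oplus R^-$, where $\operatorname{O}_N$ acts on $R^-$ by the determinant. The $R$-module $R^-$ is generated by the Pfaffians $\Pf(a)$, $a\in A^-$, see \cite{ATZ}. For $f\in A^+$ we have
$$\Pf\bigl((1+sf)a\bigr)=\Pf\bigl((1+sf)^{1/2}a(1+sf)^{1/2}\bigr)=\det(1+sf)^{1/2}\Pf(a).$$
So the Pfaffians already span $R^-$, which is therefore a quotient of $S^nA^-$. Up to a nonzero constant, $\Pf(a)$ restricts to $\prod_ia(v_i)$. This identifies $S^nA^-$ with the complementary summand of $\C[\h^{\oplus d}]^{W(D_n)}$, and (1) follows.
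\end{proof}

\subsection{Vanishing}
The Pfaffian used in the next proof is a form of the determinant-Pfaffian of Lopatin and Zubkov \cite{LZ}.

\begin{Lem}\label{Lem:vanishing}
Condition (3) of Lemma \ref{Lem:criterion} holds if $d\leqslant 3$. It also holds if $d=4$, $N=2n$ and $n\leqslant 6$.
\end{Lem}
\begin{proof}
Let $p$ be a quadratic form, and $q=a_1^2+a_2^2+a_3^2$ with $a_i$ linear. Choose $2\times2$ matrices $\tau_0$ skew-symmetric and $\tau_1,\tau_2,\tau_3$ symmetric such that $\det(\sum c_i\tau_i)=\sum c_i^2$. The $2N\times2N$ matrix
$$B(s)=(1+sp)\otimes\tau_0+s\sum_{i=1}^3a_i\otimes\tau_i$$
is skew-symmetric. Its four blocks commute, so $\det B(s)=\det((1+sp)^2+s^2q)$. Square roots with constant term $1$ are unique, hence
$$\frac{\Pf B(s)}{\Pf B(0)}=\sum_k e_k\bigl(2sp+s^2(p^2+q)\bigr).$$
The left side has degree at most $N$ in $s$.

Setting $p=0$ and taking the coefficient of $s^{2n+2}$, we get $e_{n+1}(q)=0$ for all $q$ of rank at most $3$. This settles the case $d\leqslant 3$.

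If $N=2n$, we may also take the part linear in $p$ of the coefficient of $s^{2n+1}$. This gives $(de_{n+1})_q(p)=0$. So for $d=4$, the polynomial $e_{n+1}$ on the space of quadratic forms vanishes to second order along the hypersurface $\det q=0$. It is therefore divisible by $(\det q)^2$, which has degree $8$. If $n+1\leqslant 7$, it must be zero.
\end{proof}

\subsection{Non-vanishing}
Let $E$ be the space of linear forms in $t_1,\ldots,t_d$. The group $\GL(E)$ acts on $R$, and we write $S_\lambda E$ for its irreducible polynomial representations.

\begin{Lem}\label{Lem:nonvanishing}
Condition (3) of Lemma \ref{Lem:criterion} fails in the following cases:
\begin{enumerate}
\item[(a)] $N=2n+1$, $n\geqslant 3$, $d\geqslant 4$;
\item[(b)] $N=2n$, $n\geqslant 4$, $d\geqslant 5$;
\item[(c)] $N=2n$, $n\geqslant 7$, $d\geqslant 4$.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $m=2n+2$ and $R'=\C[C_d(\so_m)]^{\operatorname{O}_m}$. Let $K$ be the degree $m$ part of the kernel of the restriction map $R'\to R$.

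{\it Step 1}. On the Cartan subalgebra of $\so_m$, which has rank $n+1$, the element $e_{n+1}(q)\in R'$ restricts to $\prod_{i=1}^{n+1}q(v_i)$. So the polarization of $e_{n+1}$ is a $\GL(E)$-equivariant embedding $S^{n+1}(S^2E)\to R'$. If condition (3) holds, its image lies in $K$.

The module $S^{n+1}(S^2E)$ is the sum of the $S_\lambda E$ over all partitions $\lambda$ of $m$ into at most $d$ even parts. In cases (a), (b), (c), respectively, it contains $S_\lambda E$ for
\begin{equation}\label{eq:partitions}
\lambda=(2n-4,2,2,2),\quad(2n-6,2,2,2,2),\quad(2n-10,4,4,4).
\end{equation}
It suffices to show that this representation does not occur in $K$.

{\it Step 2}. We describe a spanning set of $K$. The expression (\ref{eq:ideal}) holds for $\operatorname{O}_N$-invariants as well. By the first fundamental theorem, it is then a combination of products of traces, each product involving a commutator $[x_i,x_j]$. The same formula defines an invariant in the ideal of $C_d(\so_m)$. Consequently, $K$ is the image in $R'$ of the space of degree $m$ invariants on $\so_m^{\oplus d}$ that vanish on $\so_N^{\oplus d}$.

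Invariants of degree $m$ are spanned by complete contractions of the $2m$ indices of $m$ skew-symmetric matrices $u_1,\ldots,u_m$, with $u_i\in E$. Apply the second fundamental theorem for $\operatorname{O}_N$, \cite{We}, to these indices. It shows that the invariants vanishing on $\so_N^{\oplus d}$ are spanned by contractions of the following kind. Choose disjoint sets $P,Q$ of $N+1$ indices each, contract them with the determinant $\det(\delta_{ij})_{i\in P,\,j\in Q}$, and contract the remaining indices in pairs. Each such scheme of contraction gives an equivariant map $E^{\otimes m}\to K$, and the images span $K$.

{\it Step 3}. A matrix with both indices in $P\cup Q$ has one of three types: $PP$, $QQ$ or $PQ$. For the last type, skew-symmetry lets us assume that the first index lies in $P$. Exchanging two matrices of the same type performs two transpositions among the rows and columns of the determinant. So the contraction is symmetric in the matrices of each type.

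If $N=2n+1$, then $m=N+1$ and all indices lie in $P\cup Q$. The map $E^{\otimes m}\to K$ thus factors through a module $S^aE\otimes S^bE\otimes S^cE$. By the Pieri rule, every $S_\lambda E$ in $K$ has $\lambda_4=0$.

If $N=2n$, then $m=N+2$ and one pair of indices remains. If these belong to the same matrix, the contraction is zero. Otherwise, up to sign, they multiply two matrices $u_i,u_j$, and $u_iu_j=u_ju_i$ on the commuting scheme. So the map factors through a module $S^aE\otimes S^bE\otimes S^cE\otimes S^2E$. Hence every $S_\lambda E$ in $K$ has $\lambda_4+\lambda_5\leqslant 2$.

The partitions in (\ref{eq:partitions}) violate the corresponding bounds.
\end{proof}

\begin{Rem}
For $N=7$ and $d=4$, the Gram determinant $\det(\tr x_ix_j)$ is nonzero in $R'$ and spans a copy of $S_{(2,2,2,2)}E$. By Step 3 it is nonzero in $R$. It vanishes on $\h^{\oplus 4}$ because $\dim\h=3$. This is the example from Section \ref{S_intro}.
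\end{Rem}

\subsection{Proof of Theorem \ref{Thm:Chevalley}}
It remains to pass to the other exceptional algebras.

\begin{Lem}\label{Lem:Levi}
Let $L\subset G$ be a Levi subgroup with derived subgroup $L'$. If $C_d(\g)\quo G$ is reduced, then so is $C_d(\lf')\quo L'$.
\end{Lem}
\begin{proof}
Let $x\in\g$ be semisimple with centralizer $L$, and put $p=(x,0,\ldots,0)$. The space $\lf\oplus\g^{\oplus(d-1)}$ is a slice to the closed orbit $Gp$ in $\g^{\oplus d}$. On the $L$-saturated neighborhood of $p$ where $\ad x_1$ is invertible on $\g/\lf$, the equations $[x_1,x_j]=0$ force $x_j\in\lf$ scheme-theoretically. So there the slice meets $C_d(\g)$ in $C_d(\lf)$.

By Luna's slice theorem, \cite{Lu}, the morphism $C_d(\lf)\quo L\to C_d(\g)\quo G$ is \'etale at the image of $p$. Its source is $\z^{\oplus d}\times(C_d(\lf')\quo L')$, where $\z$ is the center of $\lf$. Hence the cone $C_d(\lf')\quo L'$ is reduced at its vertex, and so everywhere.
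\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Chevalley}]
Part (1) follows from \cite{LNY} and Lemma \ref{Lem:G2}. Parts (2) and (3) follow from Lemmas \ref{Lem:criterion}, \ref{Lem:vanishing} and \ref{Lem:nonvanishing}. In the negative cases $\res_d$ is not injective, so the quotient is not reduced.

Part (4) follows from Lemma \ref{Lem:Levi}. Indeed, $F_4$ has a Levi subalgebra of type $B_3$, the algebra $E_8$ has one of type $D_7$, and $E_6,E_7$ have one of type $D_4$. Together with the results of \cite{V,D,CN2} in types $A$ and $C$, this gives the first assertion of the theorem.
\end{proof}

\end{document}
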